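\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\LLL}{\mathcal L}
\newcommand{\PPP}{\mathcal P}
\newcommand{\UUU}{\mathcal U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

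\begin{document}
\title[Subgroup growth of semisimple $p$-adic groups]{Subalgebras of semisimple Lie lattices and the degree of subgroup growth of $\SL_n(\Z_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the subalgebras of finite index in a Lie lattice of a semisimple Lie algebra of dimension $D$ over $\Q_p$. We show that the associated zeta function has abscissa of convergence $(3-2\sqrt2)D+O(\sqrt{D\log D})$, with an absolute implied constant. The proof combines an inequality for covolumes, which comes from invariant theory, with a sampling argument for bilinear maps.

We deduce the same formula for the degree of subgroup growth of every compact $p$-adic Lie group with semisimple Lie algebra. In particular, the degree of $\SL_n(\Z_p)$ is asymptotic to $(3-2\sqrt2)n^2$, uniformly in $p$, and $3-2\sqrt2$ is the optimal constant in the lower bound for the degree of a $p$-adic analytic group in terms of its dimension.
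\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper has two aims. One is to locate, to leading order in the dimension, the abscissa of convergence of the zeta function which counts the subalgebras of a semisimple $p$-adic Lie lattice. The other is to determine with the same precision how fast the number of open subgroups of $\SL_n(\Z_p)$, or of any compact semisimple $p$-adic Lie group, grows with the index.

For a finitely generated profinite group $G$ let $s_m(G)$ be the number of open subgroups of index at most $m$. The \emph{degree} of $G$ is
\[
\deg G=\limsup_{m\to\infty}\frac{\log s_m(G)}{\log m}.
\]
Lubotzky and Mann \cite{LuMa91} proved that a pro-$p$ group has finite degree if and only if it is $p$-adic analytic, and du Sautoy \cite{dS93} showed that the generating function of the subgroups is then rational. The degree itself was studied by Shalev \cite{Sh99} and Klopsch \cite{Kl03}; we refer to \cite{LuSe03} for an account of the subject and its open questions. Two general estimates are well known: a uniform pro-$p$ group of dimension $D$ satisfies
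\begin{equation}\label{known}
(3-2\sqrt2)D-O(1)\leq \deg G\leq D,
\end{equation}
cf.\ \cite{Kl03,LuSe03}. The lower bound comes from the subgroups of large abelian sections. The upper bound holds because every open subgroup has $D$ generators, and it is attained by $\Z_p^D$.

For semisimple groups precise information is available in dimension three, where the zeta functions have been computed, cf.\ \cite{Il99,dS00,dSTa02,KlVo09}. To the best of our knowledge, neither the asymptotic behaviour of $\deg\SL_n(\Z_p)$ nor the best constant in the lower bound in \eqref{known} has been determined. We answer both questions by showing that semisimple groups lie at the lower end of the range \eqref{known}.

The paper is divided into two parts. The first deals with Lie lattices and contains the main argument. The second transfers the result to groups and to Lie rings over $\Z$. Throughout we write
\[
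\gamma=3-2\sqrt2=0.1715\ldots
\]

\subsection*{Part \ref{part_lie}}
Let $\g$ be a semisimple Lie algebra of dimension $D\geq3$ over $\Q_p$, and let $L\subseteq\g$ be a Lie lattice, that is, a $\Z_p$-lattice of full rank with $[L,L]\subseteq L$. Let $a_I(L)$ be the number of subalgebras of index $p^I$ in $L$. Following Grunewald, Segal and Smith \cite{GSS88} we put
\[
\zeta_L(s)=\sum_{I\geq0}a_I(L)p^{-Is},
\]
and we denote the abscissa of convergence of this series by $\alpha(L)$.

\begin{theorem}[cf.\ Theorem \ref{count}]\label{lie_intr}
For every prime $p$ and all $\g$ and $L$ as above,
\[
\alpha(L)=\gamma D+O(\sqrt{D\log D}),
\]
with an absolute implied constant.
\end{theorem}

Apart from the Killing form, the proof uses semisimplicity only through the following inequality. Here $v(A)$ is the logarithm to the base $p$ of the covolume of a lattice $A$, normalised by $v(L)=0$.

\begin{proposition}[cf.\ Proposition \ref{covolume}]\label{covolume_intr}
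There is a constant $C=C(L)$ such that
\[
v([A,B])\leq v(A)+v(B)+C
\]
for all lattices $A,B\subseteq\g$.
\end{proposition}

Let us explain how the two statements are related. If $R$ is a subalgebra, then so is every lattice between $[R,R]$ and $R$. Proposition \ref{covolume_intr} says that $[R:[R,R]]$ is at most a constant times $[L:R]$, and this implies that a single $R$ accounts for at most $p^{(\gamma D+o(1))I}$ subalgebras of index $p^I$. The difficulty is to show that few intervals of approximately this kind cover all subalgebras.

To do so we pass from a subalgebra $\Lambda$ to sublattices $A,B$ of comparatively small index for which $[A,B]$ is spanned by the mutual brackets of $O(\sqrt{D\log D})$ random elements. There are few lattices which can be spanned in this way, and $[A,B]$ serves as the lower end of the interval. A second application of the same procedure, now involving the dual of $[A,B]$, gives the upper end.

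Several of the ingredients have a history. The idea that a small subspace already produces the commutators goes back to Sims' enumeration of $p$-groups \cite{Si65}. Covering the objects to be counted by a few sets, each determined by a small sample, is the container method of Kleitman and Winston \cite{KlWi82}. Proposition \ref{covolume_intr} rests on the easy direction of the Kempf--Ness criterion \cite{KeNe79}. For the sampling step we use an argument of Flanders \cite{Fl62} together with ideas from the comparison of slice rank and analytic rank, cf.\ \cite{AKZ21,CoMo22,La24}; we prove the form of it that we need.

Proposition \ref{covolume_intr} is proved in \S\ref{section_covolume}, and Theorem \ref{lie_intr} in \S\ref{section_count}. One statement about bilinear forms over $\F_p$ is deferred to Appendix \ref{appendix}.

\subsection*{Part \ref{part_groups}}
Our result for groups holds for all primes, and the groups need not be pro-$p$ or torsion-free.

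\begin{theorem}[cf.\ Theorem \ref{degree}]\label{group_intr}
Let $G$ be a compact $p$-adic Lie group of dimension $D\geq3$ whose Lie algebra is semisimple. Then
\[
\deg G=\gamma D+O(\sqrt{D\log D}),
\]
with an absolute implied constant. In particular, for $n\geq2$,
\[
\deg\SL_n(\Z_p)=(3-2\sqrt2)n^2+O(n\sqrt{\log n}).
\]
\end{theorem}

The dimension is taken over $\Q_p$, so that the theorem also gives an asymptotic formula for $\SL_2$ over the ring of integers of a $p$-adic field of large degree. It further shows that the lower bound in \eqref{known} cannot be improved to leading order:

\begin{cor}[cf.\ Corollary \ref{best_constant}]
For every prime $p$, the infimum of $\deg G/\dim G$ over all $p$-adic analytic pro-$p$ groups $G$ of dimension $D$ has lower limit $3-2\sqrt2$ as $D\to\infty$.
\end{cor}

Our estimates are uniform enough in $p$ to be inserted into an Euler product. The abscissa of convergence of the subring zeta function of a Lie ring of finite rank over $\Z$ is rational by \cite{dSGr00}, and we find its size in the semisimple case.

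\begin{theorem}[cf.\ Theorem \ref{global}]\label{global_intr}
Let $\LLL$ be a Lie ring, free of rank $D\geq3$ over $\Z$, such that $\LLL\otimes\Q$ is semisimple. Then the subring zeta function of $\LLL$ has abscissa of convergence $\gamma D+O(\sqrt{D\log D})$, with an absolute implied constant.
\end{theorem}

We do not determine the exact degree of $\SL_n(\Z_p)$ for any individual $n\geq3$, and our upper bound improves on \eqref{known} only in large dimension. The error term arises from the sampling step, and we expect that it is much larger than the truth:

\begin{conjecture}
We have $\deg\SL_n(\Z_p)=(3-2\sqrt2)n^2+O(1)$.
\end{conjecture}

Groups are treated in \S\ref{section_groups}, and Lie rings over $\Z$ in \S\ref{section_global}.

\section{Notation and conventions}\label{section_notation}
\subsection{General notation}
\begin{itemize}
\item $p$ is a prime, $\val_p$ is the valuation on $\Q_p$ with $\val_p(p)=1$, and $\log$ is the natural logarithm.
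\item If $W$ is a finite $\Z_p$-module, $\ell(W)=\log_p|W|$ is its length.
\item $\g$ is a semisimple Lie algebra over $\Q_p$ of dimension $D\geq3$, and $\kappa$ is its Killing form. The trilinear form $\omega(x,y,z)=\kappa([x,y],z)$ is alternating.
\item The constant $\gamma=(\sqrt2-1)^2$ enters through the identity
\begin{equation}\label{square}
\gamma a(a+b)-b(a-b)=\big(b-(\sqrt2-1)a\big)^2.
\end{equation}
\end{itemize}

\subsection{Lattices}
A \emph{lattice} is a free $\Z_p$-submodule of $\g$ of rank $D$. We fix a Lie lattice $L$.
\begin{itemize}
\item If $A=gL$ with $g\in\GL(\g)$, then $v(A)=\val_p(\det g)$. Thus $\ell(A/A')=v(A')-v(A)$ for lattices $A'\subseteq A$.
\item $[A,B]$ is the $\Z_p$-span of all $[x,y]$ with $x\in A$, $y\in B$. It is a lattice because $[\g,\g]=\g$.
\item $A^\vee=\{x\in\g\mid\kappa(x,A)\subseteq\Z_p\}$ is the dual lattice. With $c_0=v(L^\vee)$ we have
\begin{equation}\label{dual}
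v(A^\vee)=c_0-v(A),
\end{equation}
and $c_0\leq0$ because $L\subseteq L^\vee$.
\item A lattice has fewer than $p^D$ sublattices of index $p$. Hence for real $t\geq0$ it has at most $2p^{Dt}$ sublattices of index $\leq p^t$. By duality it is contained with index $\leq p^t$ in at most $2p^{Dt}$ lattices.
\end{itemize}

\subsection{Parameters}\label{section_parameters}
The following numbers depend only on $D$:
\[
K=\Big\lceil\sqrt{D/\log D}\,\Big\rceil+1,\qquad
k=\big\lceil(4K+1)\log D\big\rceil+3,\qquad
r=3k,\qquad
\beta=\gamma D+6r+\frac{4D}{K-1}.
\]
We have $K\geq2$ and
\[
4\sqrt{D\log D}\leq k\leq4\sqrt{D\log D}+9\log D+4\leq12\sqrt{D\log D}.
\]
Therefore
\begin{equation}\label{beta}
3k^2\geq D+2
\qquad\text{and}\qquad
\beta\leq\gamma D+220\sqrt{D\log D}.
\end{equation}
We have made no attempt to optimise the constant.

\part{Subalgebras of Lie lattices}\label{part_lie}
\section{An inequality for covolumes}\label{section_covolume}
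The group $\GL_D\times\GL_D\times\GL_D$ acts on arrays $t=(t_{ijl})_{1\leq i,j,l\leq D}$, one factor on each index. By an \emph{invariant} we mean a polynomial in the $t_{ijl}$ which is fixed by $\SL_D\times\SL_D\times\SL_D$. Let $F$ be a homogeneous invariant of degree $d$. Over an algebraically closed field every invertible matrix is a scalar multiple of a matrix of determinant one, so that
\begin{equation}\label{semiinvariant}
F\big((g_1,g_2,g_3)\cdot t\big)^D=(\det g_1\det g_2\det g_3)^d\,F(t)^D.
\end{equation}
Let $\omega_L$ be the array of values of $\omega$ on a fixed basis of $L$. Its entries lie in $\Z_p$.

\begin{lemma}\label{semistable}
There is a homogeneous invariant $F$ of degree $d>0$, with coefficients in $\Z$, such that $F(\omega_L)\neq0$.
\end{lemma}

\begin{proof}
The structure constants of $L$ generate a finitely generated extension of $\Q$, which we embed into $\C$. They then define a complex Lie algebra with non-degenerate Killing form. Choose a basis $e_1,\ldots,e_D$ of a compact real form of this algebra with $\kappa(e_i,e_j)=-\delta_{ij}$, and put $c_{ijl}=\omega(e_i,e_j,e_l)$. The array $c$ is real and alternating, and
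\[
\sum_{j,l}c_{ijl}c_{i'jl}=-\kappa(e_i,e_{i'})=\delta_{ii'}.
\]
Thus each of the three ways of writing $c$ as a $D\times D^2$ matrix gives a matrix with orthonormal rows. This property is preserved by triples of unitary matrices.

Let $g\in\SL_D(\C)^3$. By the singular value decomposition, the Hermitian norm of $g\cdot c$ satisfies
\[
\|g\cdot c\|^2=\sum_{i,j,l}|c'_{ijl}|^2\lambda_i\mu_j\nu_l,
\]
where $c'$ is the image of $c$ under a triple of unitary matrices, and $\lambda_i,\mu_j,\nu_l$ are positive numbers with $\prod\lambda_i=\prod\mu_j=\prod\nu_l=1$. The weights $|c'_{ijl}|^2/D$ form a probability distribution whose three marginals are uniform. The weighted inequality of arithmetic and geometric means therefore gives
\[
\|g\cdot c\|^2\geq D\Big(\prod_i\lambda_i\prod_j\mu_j\prod_l\nu_l\Big)^{1/D}=D.
\]
Hence $0$ is not in the closure of the orbit of $c$. Orbits being constructible, this closure is also the Zariski closure. Invariants of a reductive group separate disjoint closed invariant subsets (cf.\ \cite[Chapter 1, \S2]{MFK94}), so some homogeneous invariant of positive degree does not vanish at $c$. The invariants of a given degree are the solutions of a system of linear equations over $\Q$, so we may take this invariant to have integer coefficients. Finally, $\omega_L$ is obtained from $c$ by a change of basis, and the lemma follows from \eqref{semiinvariant}.
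\end{proof}

We fix such an $F$ and put
\begin{equation}\label{def_C}
C=\frac Dd\val_pF(\omega_L)\geq0.
\end{equation}

\begin{proposition}\label{covolume}
For all lattices $A,B\subseteq\g$ the \emph{defect}
\[
\delta(A,B):=v(A)+v(B)+C-v([A,B])
\]
is non-negative.
\end{proposition}

\begin{proof}
Put $E=[A,B]^\vee$. Then $\omega(A,B,E)\subseteq\Z_p$. So the array of $\omega$ with respect to bases of $A$, $B$ and $E$ is integral, and so is the value of $F$ on it. By \eqref{semiinvariant} this means that
\[
d\big(v(A)+v(B)+v(E)\big)+D\val_pF(\omega_L)\geq0.
\]
It remains to note that $v(E)\leq-v([A,B])$ by \eqref{dual}.
\end{proof}

\begin{rem}
The defect does not change when $A$ or $B$ is multiplied by a power of $p$. The inequality is therefore sharp up to the value of $C$.
\end{rem}

\section{Counting subalgebras}\label{section_count}
In view of \eqref{beta}, the following statement contains Theorem \ref{lie_intr}.

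\begin{theorem}\label{count}
Let $C$ be as in \eqref{def_C}.
\begin{enumerate}[label=(\roman*)]
\item\label{count1} For every integer $I\geq0$ we have, with $J=I+C$,
\[
a_I(L)\leq16\,(12J+4)^D\,p^{\beta J}.
\]
\item\label{count2} We have $\gamma D-\frac1{4D}\leq\alpha(L)\leq\beta$.
\end{enumerate}
\end{theorem}

The main step is to place every subalgebra in one of a small number of short intervals of lattices.

\begin{lemma}\label{intervals}
Let $I\geq0$ be an integer, and put $J=I+C$ and $e=J/(K-1)$. There is a set $\PPP$ of at most $16\,p^{6rJ+3De}$ pairs of lattices $M\subseteq R$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every subalgebra $\Lambda$ of index $p^I$ in $L$ satisfies $M\subseteq\Lambda\subseteq R$ for some $(M,R)\in\PPP$.
\item Every $(M,R)\in\PPP$ satisfies $v(M)\leq2v(R)+5e+C$.
\end{enumerate}
\end{lemma}

Its proof is given in \S\ref{section_proof_intervals}. Inside an interval we will ignore the bracket and use the following estimate.

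\begin{lemma}\label{abelian}
Let $W$ be an abelian group of order $p^m$ which can be generated by $D$ elements. Then $W$ has at most $(4u+4)^Dp^{\gamma D(m+u)}$ subgroups of index $p^u$.
\end{lemma}

\begin{proof}
By duality we may count subgroups of order $p^u$ instead. Put $m_i=\ell(p^{i-1}W/p^iW)\leq D$ for $i\geq1$, and define $u_i\leq m_i$ in the same way for a subgroup. By Birkhoff's formula (cf.\ \cite{Bu94}), the number of subgroups with a given sequence $(u_i)$ is
\[
\prod_{i\geq1}p^{u_{i+1}(m_i-u_i)}\binom{m_i-u_{i+1}}{u_i-u_{i+1}}_{\!p}.
\]
A Gaussian binomial coefficient satisfies $\binom ab_p\leq4p^{b(a-b)}$. In the product it equals $1$ unless $u_i>u_{i+1}$, which happens for at most $D$ values of $i$. So the product is at most $4^Dp^{\sum_iu_i(m_i-u_i)}$, and \eqref{square} gives
\[
\sum_iu_i(m_i-u_i)\leq\gamma\sum_im_i(m_i+u_i)\leq\gamma D(m+u).
\]
The sequences $(u_i)$ correspond to partitions of $u$ into at most $D$ parts, and there are at most $(u+1)^D$ of these.
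\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
\begin{enumerate}[label=(\roman*)]
\item Let $(M,R)\in\PPP$. The lattices $\Lambda$ between $M$ and $R$ with $v(\Lambda)=I$ correspond to the subgroups of index $p^u$ in the group $R/M$ of order $p^m$, where $u=I-v(R)$ and $m=v(M)-v(R)$. We may assume that $0\leq u\leq m$. By Lemma \ref{intervals},
\[
m+u=I+v(M)-2v(R)\leq J+5e.
\]
Since $e\leq J$, it follows that $u\leq3J$. As $5\gamma<1$, Lemma \ref{abelian} leaves at most $(12J+4)^Dp^{\gamma DJ+De}$ possibilities for $\Lambda$. Multiplying by $|\PPP|$ and using $\gamma DJ+6rJ+4De=\beta J$ we obtain the claim.

\item The upper bound follows from \ref{count1}. For the lower bound we recall the usual construction. Let $j$ be the integer nearest to $(\sqrt2-1)D$, and let $h\geq1$. The graphs of the homomorphisms $(\Z/p^h\Z)^{D-j}\to(\Z/p^h\Z)^j$ are $p^{hj(D-j)}$ subgroups of index $p^{hj}$ in $(\Z/p^h\Z)^D\simeq p^hL/p^{2h}L$. Every lattice between $p^{2h}L$ and $p^hL$ is a subalgebra, so $a_{h(D+j)}(L)\geq p^{hj(D-j)}$. Thus $\alpha(L)$ is at least
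\begin{equation}\label{lower}
\frac{j(D-j)}{D+j}=\gamma D-\frac{(j-(\sqrt2-1)D)^2}{D+j}\geq\gamma D-\frac1{4D},
\end{equation}
where we used \eqref{square} again.\qedhere
\end{enumerate}
\end{proof}

\subsection{Auxiliary results}
The lattice $[A,B]$ can depend heavily on a few directions in $A$ or $B$. We single out the pairs for which this does not happen.

\begin{definition}
A pair of lattices $(A,B)$ is \emph{stable} if
\[
\ell\big([A,B]/[A',B']\big)\leq K\big(\ell(A/A')+\ell(B/B')\big)
\]
for all lattices $A'\subseteq A$ and $B'\subseteq B$.
\end{definition}

\begin{lemma}\label{stabilise}
For any lattices $A,B$ there is a stable pair $(A',B')$ with $A'\subseteq A$, $B'\subseteq B$,
\[
\ell(A/A')+\ell(B/B')\leq\frac{\delta(A,B)}{K-1}
\qquad\text{and}\qquad
\delta(A',B')\leq\delta(A,B).
\]
\end{lemma}

\begin{proof}
If $(A,B)$ is not stable, choose sublattices $A_1,B_1$ which violate the defining inequality, and put $t=\ell(A/A_1)+\ell(B/B_1)$. Then $t\geq1$ and
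\[
\delta(A_1,B_1)=\delta(A,B)+t-\ell\big([A,B]/[A_1,B_1]\big)<\delta(A,B)-(K-1)t.
\]
Replace $(A,B)$ by $(A_1,B_1)$ and repeat. The defect never becomes negative by Proposition \ref{covolume}. Hence the process stops, and the sum of the numbers $t$ is at most $\delta(A,B)/(K-1)$.
\end{proof}

Stability will be used after reduction modulo $p$, through the next proposition.

\begin{proposition}\label{sampling}
Let $X,Y$ be finite-dimensional vector spaces over $\F_p$, and let $\Xi$ be a space of bilinear forms on $X\times Y$ with $\dim\Xi\leq D$. Suppose that
\begin{equation}\label{hypothesis}
\dim\{\xi\in\Xi\mid\xi(X',Y')=0\}\leq K(\codim X'+\codim Y')
\end{equation}
for all subspaces $X'\subseteq X$ and $Y'\subseteq Y$. Choose $x_1,\ldots,x_r\in X$ and $y_1,\ldots,y_r\in Y$ uniformly and independently. Then with probability at least $1/2$ no non-zero $\xi\in\Xi$ vanishes on all the pairs $(x_i,y_j)$.
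\end{proposition}

The proof can be found in Appendix \ref{appendix}.

\begin{cor}\label{few}
Let $A_0,B_0$ be lattices and $t\geq0$. Let $(A,B)$ run over the stable pairs with $A\subseteq A_0$, $B\subseteq B_0$ and $\ell(A_0/A)+\ell(B_0/B)\leq t$. Then $[A,B]$ takes at most $2p^{rt}$ different values.
\end{cor}

\begin{proof}
Let $(A,B)$ be such a pair and $M=[A,B]$. Put $X=A/pA$, $Y=B/pB$ and $\Xi=\Hom(M,\F_p)$. Composition with the bracket identifies $\Xi$ with a $D$-dimensional space of bilinear forms on $X\times Y$. Let $X'\subseteq X$ and $Y'\subseteq Y$ be subspaces with preimages $A'\subseteq A$ and $B'\subseteq B$. The forms which vanish on $X'\times Y'$ are the homomorphisms which factor through $M/[A',B']$. So stability implies \eqref{hypothesis}.

By Proposition \ref{sampling} and Nakayama's lemma, the brackets $[x_i,y_j]$ span $M$ over $\Z_p$ for all $(x_1,\ldots,x_r,y_1,\ldots,y_r)$ in an open subset of $A^r\times B^r$ of relative Haar measure at least $1/2$. For the Haar probability measure on $A_0^r\times B_0^r$ this subset has measure at least $p^{-rt}/2$. A tuple determines the span of its brackets, so the subsets belonging to different lattices $M$ are disjoint.
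\end{proof}

\subsection{Proof of Lemma \ref{intervals}}\label{section_proof_intervals}
\begin{proof}[Proof of Lemma \ref{intervals}]
We attach a pair $(M,R)$ to each subalgebra $\Lambda\subseteq L$ with $v(\Lambda)=I$, and let $\PPP$ be the set of all pairs obtained in this way.

\emph{The lower end.} Since $[\Lambda,\Lambda]\subseteq\Lambda$, we have $\delta(\Lambda,\Lambda)\leq I+C=J$. Lemma \ref{stabilise} gives a stable pair $(A,B)$ of sublattices of $\Lambda$ with
\begin{equation}\label{first_pair}
\ell(\Lambda/A)+\ell(\Lambda/B)\leq e,\qquad\delta(A,B)\leq J.
\end{equation}
Put $M=[A,B]$. Then $M\subseteq\Lambda$.

\emph{The upper end.} We have $\omega(A,B,M^\vee)\subseteq\Z_p$. As $\omega$ is alternating, this says that
\begin{equation}\label{inclusion}
[A,M^\vee]\subseteq B^\vee.
\end{equation}
Together with \eqref{dual} we get
\[
\delta(A,M^\vee)\leq v(A)+\big(c_0-v(M)\big)+C-\big(c_0-v(B)\big)=\delta(A,B)\leq J.
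\]
A second application of Lemma \ref{stabilise} gives a stable pair $(A',N)$ with $A'\subseteq A$, $N\subseteq M^\vee$ and
\begin{equation}\label{second_pair}
\ell(A/A')+\ell(M^\vee/N)\leq e.
\end{equation}
Define
\[
P=[A',N],\qquad R_1=P^\vee,\qquad R_2=[N,R_1]^\vee,\qquad R_0=R_1\cap R_2,\qquad R=R_0+\Lambda.
\]
Clearly $M\subseteq\Lambda\subseteq R$, which is the first property.

\emph{Covolumes.} By \eqref{inclusion} we have $P\subseteq B^\vee$, so $B\subseteq R_1$. By the definition of $R_1$ we have $\omega(A',N,R_1)\subseteq\Z_p$, so $A'\subseteq R_2$. Thus $R_0$ contains $A'\cap B$, and \eqref{first_pair} and \eqref{second_pair} give
\begin{equation}\label{close}
\ell(R/R_0)=\ell\big(\Lambda/(\Lambda\cap R_0)\big)\leq\ell(\Lambda/A')+\ell(\Lambda/B)\leq2e.
\end{equation}
Next, $v(N)\leq c_0-v(M)+e$ by \eqref{second_pair}. Proposition \ref{covolume} for the pair $(N,R_1)$ therefore yields
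\[
v(R_2)=c_0-v([N,R_1])\geq c_0-v(N)-v(R_1)-C\geq v(M)-e-v(R_1)-C.
\]
Since $R_0$ is contained in both $R_1$ and $R_2$, we conclude with \eqref{close} that
\[
v(M)\leq v(R_1)+v(R_2)+e+C\leq2v(R_0)+e+C\leq2v(R)+5e+C.
\]
This is the second property.

\emph{The number of pairs.} We count the possibilities for $M$, $N$, $P$ and $R$ in this order.
\begin{itemize}
\item We have $\ell(L/A)+\ell(L/B)\leq2I+e$. By Corollary \ref{few} with $A_0=B_0=L$, there are at most $2p^{r(2I+e)}$ possibilities for $M$.
\item Given $M$, there are at most $2p^{De}$ possibilities for $N$ by \eqref{second_pair}.
\item We have $\ell(L/A')+\ell(M^\vee/N)\leq I+2e$. Given $M$, Corollary \ref{few} with $A_0=L$ and $B_0=M^\vee$ leaves at most $2p^{r(I+2e)}$ possibilities for $P$.
\item The lattices $N$ and $P$ determine $R_0$. Given these, there are at most $2p^{2De}$ possibilities for $R$ by \eqref{close}.
\end{itemize}
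Hence $|\PPP|\leq16\,p^{3r(I+e)+3De}$, and the lemma follows because $I+e\leq2J$.
\end{proof}

\part{Growth results for groups and Lie rings}\label{part_groups}
In this part we apply Theorem \ref{count}. If $p$ is small compared with $D$, open subgroups need not correspond to subalgebras. In \S\ref{section_groups} we get around this by passing to uniform subgroups of bounded index, which costs at most $1$ in the degree. In \S\ref{section_global} we use the fact that the constant $C$ of a Lie ring over $\Z$ vanishes at almost all primes.

\section{The degree of a compact $p$-adic Lie group}\label{section_groups}
Let $G$ be a compact $p$-adic Lie group of dimension $D\geq3$. For the moment its Lie algebra is arbitrary. The group $G$ has an open normal subgroup $U$ which is a uniform pro-$p$ group of dimension $D$, cf.\ \cite[Corollary 8.34]{DDMS99}. We need the following facts from \cite{DDMS99}.
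\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} Every closed subgroup of $U$ is topologically generated by $D$ elements. It has an open characteristic subgroup which is uniform and whose index is bounded in terms of $p$ and $D$ (Theorems 3.8, 3.10 and 4.5).
\item\label{U2} The set $U$ has the structure of a Lie lattice $L$ in the Lie algebra of $G$. For $h\geq0$ we have $U^{p^h}=p^hL$, and the additive and multiplicative cosets of this set coincide. Every uniform closed subgroup of $U$ is a subalgebra of $L$ (Corollary 4.15, Theorem 4.30, Proposition 4.31 and \S9.5).
\item\label{U3} We have $[U^{p^h},U^{p^h}]\subseteq U^{p^{2h}}$ (Proposition 1.16 and Theorem 3.6), so that $U^{p^h}/U^{p^{2h}}\simeq(\Z/p^h\Z)^D$.
\end{enumerate}
An open subgroup of $U$ is a union of cosets of $U^{p^h}$ for large $h$. So by \ref{U2} a uniform open subgroup has the same index in $U$ as in $L$.

\begin{theorem}\label{degree}
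We have $\deg G\geq\gamma D-\frac1{4D}$. If the Lie algebra of $G$ is semisimple, then $\deg G\leq\beta+1$.
\end{theorem}

Theorem \ref{group_intr} follows from this and \eqref{beta}. For the upper bound we count extensions of bounded index by the familiar argument with cocycles, cf.\ \cite{Sh99} and \cite[Chapter 1]{LuSe03}.

\begin{lemma}\label{extensions}
For every $b\geq1$ there is a constant $c=c(G,U,b)$ with the following property. If $H_0$ is an open subgroup of index $p^I$ in $U$, then at most $c(I+1)^cp^I$ subgroups of $G$ contain $H_0$ as a normal subgroup of index at most $b$.
\end{lemma}

\begin{proof}
Put $\Gamma=N_G(H_0)/H_0$ and $Q=N_U(H_0)/H_0$. Then $Q$ is a normal $p$-subgroup of $\Gamma$ with $|Q|\leq p^I$ and $[\Gamma:Q]\leq[G:U]$. There are finitely many groups $\Phi$ of order at most $b$, so it suffices to bound the number of homomorphisms $\Phi\to\Gamma$ for each of them.

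The number of homomorphisms $\Phi\to\Gamma/Q$ is at most $[G:U]^b$. We lift them successively along the derived series $(Q^{(i)})$ of $Q$. This series has at most $1+\log_2(I+1)$ non-trivial factors, because $Q$ has nilpotency class at most $I$. Put $W=Q^{(i)}/Q^{(i+1)}$. A homomorphism $\Phi\to\Gamma/Q^{(i)}$ has either no lift to $\Gamma/Q^{(i+1)}$ or exactly
\[
|Z^1(\Phi,W)|\leq|W|\cdot|H^1(\Phi,W)|
\]
lifts. The group $W$ has $D$ generators by \ref{U1}. The group $H^1(\Phi,W)$ is a subquotient of $W^{|\Phi|}$ and is annihilated by $|\Phi|$, so its order is at most $b^{bD}$. The number of homomorphisms $\Phi\to\Gamma$ is therefore at most
\[
[G:U]^b\cdot|Q|\cdot b^{bD(1+\log_2(I+1))}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
Let $j$ be as in \eqref{lower}. By \ref{U3}, the construction in the proof of Theorem \ref{count}\ref{count2} gives $p^{hj(D-j)}$ subgroups of index $[G:U]p^{h(D+j)}$ in $G$ for every $h\geq1$. The lower bound now follows from \eqref{lower}.

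Suppose that the Lie algebra is semisimple, and let $H\leq G$ be open of index at most $m$. By \ref{U1}, the group $H\cap U$ has a uniform characteristic subgroup $H_0$ of bounded index. Thus $H_0$ is normal in $H$ and $[H:H_0]\leq b$, where $b$ depends only on $G$ and $U$. In particular $[U:H_0]\leq bm$. By \ref{U2} there are at most $a_I(L)$ such groups $H_0$ of index $p^I$ in $U$. Lemma \ref{extensions} gives
\[
s_m(G)\leq c\sum_{I:\ p^I\leq bm}a_I(L)(I+1)^cp^I,
\]
and by Theorem \ref{count} the right hand side is at most $m^{\beta+1+o(1)}$ as $m\to\infty$.
\end{proof}

\begin{cor}\label{best_constant}
Fix $p$, and let $\gamma_D$ be the infimum of $\deg G/D$ over all $p$-adic analytic pro-$p$ groups $G$ of dimension $D$. Then $\liminf_{D\to\infty}\gamma_D=3-2\sqrt2$.
\end{cor}

\begin{proof}
The lower bound in Theorem \ref{degree} holds for all these groups. The upper bound applies to the open pro-$p$ subgroups of $\SL_n(\Z_p)$ for every $n\geq2$.
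\end{proof}

\section{Lie rings over $\Z$}\label{section_global}
Let $\LLL$ be as in Theorem \ref{global_intr}, and put $L_p=\LLL\otimes\Z_p$. The subring zeta function has the Euler product
\[
\zeta_\LLL(s)=\sum_{\Lambda}[\LLL:\Lambda]^{-s}=\prod_p\zeta_{L_p}(s),
\]
where $\Lambda$ runs over the Lie subrings of finite index, cf.\ \cite{GSS88}.

\begin{theorem}\label{global}
The abscissa of convergence of $\zeta_\LLL$ lies between $\gamma D-\frac1{4D}$ and $\beta+1$.
\end{theorem}

\begin{proof}
The lower bound already holds for a single Euler factor. For the upper bound we use one basis of $\LLL$ for all $p$. The array $\omega_{L_p}$ then has entries in $\Z$ and does not depend on $p$, so that we may use the same invariant $F$ for all $p$. Its value on this array is a non-zero integer. Hence the constant \eqref{def_C} is zero for all but finitely many $p$.

Let $s>\beta+1$ be real. All Euler factors converge by Theorem \ref{count}. At the primes with $C=0$ the same theorem gives
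\[
0\leq\zeta_{L_p}(s)-1\leq16\sum_{I\geq1}(12I+4)^Dp^{(\beta-s)I}\ll_Dp^{\beta-s}.
\]
Since $\sum_pp^{\beta-s}<\infty$, the product converges.
\end{proof}

\appendix
\section{Spaces of bilinear forms over a finite field}\label{appendix}
Here we prove Proposition \ref{sampling}. The plan is to show that \eqref{hypothesis} allows only few forms of small rank, and then to apply a union bound. We write $\E$ for expectation, taken with respect to the uniform distribution unless another one is specified.

\subsection{Spaces of small average rank}
Since $p$ may be small, we need the Schwartz--Zippel lemma with multiplicities from \cite{DKSS13}: if $f\in\F_p[t_1,\ldots,t_N]$ is a non-zero polynomial, then its order of vanishing at the points of $\F_p^N$ is on average at most $(\deg f)/p$.

\begin{lemma}\label{flanders}
Let $\UUU$ be a space of bilinear forms on $X\times Y$. There are subspaces $X'\subseteq X$ and $Y'\subseteq Y$ such that all forms in $\UUU$ vanish on $X'\times Y'$ and
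\[
\codim X'+\codim Y'\leq4\,\E_{\xi\in\UUU}\rk\xi.
\]
\end{lemma}

\begin{proof}
We may assume that $\UUU\neq0$. Let a bar denote extension of scalars to an algebraic closure of $\F_p$, and let $\rho$ be the largest rank of a form in $\overline\UUU$. With respect to bases of $X$ and $Y$, some $\rho\times\rho$ minor is a non-zero polynomial of degree $\rho$ in the coordinates on $\UUU$. It vanishes to order at least $\rho-\rk\xi$ at $\xi$. Hence $\rho-\E\rk\xi\leq\rho/p\leq\rho/2$, that is, $\rho\leq2\,\E\rk\xi$.

Let $\xi\in\overline\UUU$ have rank $\rho$, and choose $x_i\in\overline X$ and $y_j\in\overline Y$ with $\Delta=\det(\xi(x_i,y_j))_{1\leq i,j\leq\rho}\neq0$. Let $x_0$ and $y_0$ lie in the left and right kernel of $\xi$, respectively. For $\eta\in\overline\UUU$ the polynomial
\[
\det\big((\xi+t\eta)(x_i,y_j)\big)_{0\leq i,j\leq\rho}=t\,\eta(x_0,y_0)\Delta+O(t^2)
\]
vanishes identically by the maximality of $\rho$. So $\overline\UUU$ vanishes on the product of the two kernels, whose codimensions add up to $2\rho$.

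It remains to descend to $\F_p$. Among the pairs of subspaces of $\overline X$ and $\overline Y$ on whose product $\overline\UUU$ vanishes, call those with the least sum of codimensions optimal. If $(X_1,Y_1)$ and $(X_2,Y_2)$ are optimal, then $\overline\UUU$ also vanishes on $(X_1+X_2)\times(Y_1\cap Y_2)$ and on $(X_1\cap X_2)\times(Y_1+Y_2)$. The sum of all four codimensions is unchanged, so both new pairs are optimal. Consequently there is an optimal pair whose first member contains the first members of all others. Its second member is the annihilator of the first, so this pair is unique. It is therefore Galois invariant and defined over $\F_p$.
\end{proof}

\subsection{Forms of small rank}
From now on let $\Xi$ be as in Proposition \ref{sampling}. By \eqref{hypothesis} and Lemma \ref{flanders}, every subspace $\UUU\subseteq\Xi$ satisfies
\begin{equation}\label{average_rank}
\dim\UUU\leq4K\,\E_{\xi\in\UUU}\rk\xi.
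\end{equation}
For integers $t\geq0$ put
\[
Z_t=\sum_{\xi\in\Xi}p^{-t\rk\xi},\qquad z_t=\log_pZ_t.
\]
The sequence $(Z_t)$ is non-increasing, and $1\leq Z_t\leq p^D$.

\begin{lemma}\label{partition}
With $k$ as in \S\ref{section_parameters} we have $Z_k\leq1+p^{-2}$.
\end{lemma}

\begin{proof}
Let $t\geq1$. For $\mathbf x=(x_1,\ldots,x_t)\in X^t$ let $\Xi_{\mathbf x}$ be the subspace of those $\xi\in\Xi$ whose left kernel contains all $x_i$. A given $\xi$ lies in $\Xi_{\mathbf x}$ for a proportion $p^{-t\rk\xi}$ of all $\mathbf x$. So there are $|X|^tZ_t$ pairs $(\mathbf x,\xi)$ with $\xi\in\Xi_{\mathbf x}$. Choose one of these pairs uniformly at random. Then
\[
\E\,p^{-\dim\Xi_{\mathbf x}}=\frac1{Z_t}
\qquad\text{and}\qquad
\E\,p^{\rk\xi}=\frac{Z_{t-1}}{Z_t}.
\]
By Jensen's inequality, $\E\dim\Xi_{\mathbf x}\geq z_t$ and $\E\rk\xi\leq z_{t-1}-z_t$. Conditionally on $\mathbf x$, the form $\xi$ is uniformly distributed in $\Xi_{\mathbf x}$. We may therefore apply \eqref{average_rank} to $\Xi_{\mathbf x}$ and average over $\mathbf x$ to get
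\[
z_t\leq\E\dim\Xi_{\mathbf x}\leq4K\,\E\rk\xi\leq4K(z_{t-1}-z_t).
\]
Thus $z_t\leq\big(1-\frac1{4K+1}\big)z_{t-1}$, and by induction $z_t\leq D\exp\big(-\frac t{4K+1}\big)$. For $t=k-3$ this gives $Z_{k-3}\leq p$. Every non-zero form has rank at least one, so
\[
Z_k-1\leq p^{-3}(Z_{k-3}-1)\leq p^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{sampling}]
Let $\psi$ be a non-trivial additive character of $\F_p$. The average of $\psi$ over the values of a bilinear form of rank $\rho$ is $p^{-\rho}$. Let $T=(T_{ij})$ be a uniformly distributed $r\times r$ matrix over $\F_p$. By the orthogonality of characters, the probability that a given $\xi$ vanishes on all pairs $(x_i,y_j)$ equals
\[
\E_T\,\E_{x,y}\,\psi\Big(\sum_{i,j}T_{ij}\,\xi(x_i,y_j)\Big)=\E_T\,p^{-\rk T\cdot\rk\xi},
\]
because the form $T\otimes\xi$ on $X^r\times Y^r$ has rank $\rk T\cdot\rk\xi$. The sum of these probabilities over all $\xi\neq0$ is $\E_T(Z_{\rk T}-1)$.

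A matrix of rank at most $k$ is the product of an $r\times k$ and a $k\times r$ matrix. Since $r=3k$, the event $\rk T\leq k$ has probability at most $p^{2rk-r^2}=p^{-3k^2}$. By Lemma \ref{partition} and \eqref{beta} we conclude that
\[
\E_T(Z_{\rk T}-1)\leq(Z_k-1)+p^{D-3k^2}\leq2p^{-2}\leq\frac12.\qedhere
\]
\end{proof}

\end{document}
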